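\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\kk}{\overline{k}}
\newcommand{\XX}{\overline{X}}
\newcommand{\YY}{\overline{Y}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\SB}{SB}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
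\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{notation}[equation]{Notation}
\newtheorem{question}[equation]{Question}

\title[Stably birational homogeneous varieties]{Stably birational projective homogeneous varieties that are not birational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Amitsur's conjecture and the quadratic Zariski problem ask whether stably birational varieties of equal dimension are birational, for Severi--Brauer varieties and for quadrics respectively. We show that for arbitrary projective homogeneous varieties the answer is negative. The counterexamples are Weil restrictions of conics.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field, and let $X$ be a projective homogeneous variety over $k$, that is, a variety of parabolic subgroups of a semisimple $k$-group. Such a variety is rational as soon as it has a point. Hence two such varieties are stably birational if and only if each has a point over the function field of the other. Birational equivalence is much harder to decide, and the basic problem is the Zariski problem for this class of varieties.

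\begin{question}
\label{Zariski}
Are stably birational projective homogeneous varieties of the same dimension birational?
\end{question}

For Severi--Brauer varieties a positive answer is Amitsur's conjecture \cite{Ami55}. It was extended to generalized Severi--Brauer varieties by D.\,Krashen \cite{Kr08}, and to products of Severi--Brauer varieties by J.\,Koll\'ar \cite[Conjecture 4]{Kol25}. For quadrics Question \ref{Zariski} is the quadratic Zariski problem (see \cite{To09}). Products of conics and of Severi--Brauer surfaces are treated in \cite{Kol05} and \cite{Ho09}. A recent positive result is the following.

\begin{theorem}[{\cite[Theorem 1]{Kol25}}]
If $n+1$ has at least two distinct prime factors, then stably birational Severi--Brauer varieties of dimension $n$ are birational.
\end{theorem}

Without homogeneity the answer has been known to be negative since \cite{BCSS85}. To our knowledge no projective homogeneous counterexample has been given. In this paper we construct one.

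\begin{theorem}
\label{main}
Let $k_0$ be a field of characteristic zero, let $m\geqslant 5$ and $n=(3^m-1)/2$. There are a finitely generated extension $k/k_0$, field extensions $E/k$ and $E'/k$ of degree $n$, and smooth conics $C$ over $E$ and $C'$ over $E'$, such that the $n$-dimensional projective homogeneous varieties
$$
X=R_{E/k}C,\qquad X'=R_{E'/k}C'
$$
have the following properties.
\begin{enumerate}
\item The varieties $X\times\Pro^n$ and $X'\times\Pro^n$ are birational.
\item The varieties $X$ and $X'$ are not birational.
\end{enumerate}
\end{theorem}

Both varieties are forms of $(\Pro^1)^n$ with Picard number $1$. We distinguish them by finding all Mori fibre spaces birational to $X$.

\begin{definition}
A smooth Fano variety with Picard number $1$ is \emph{birationally rigid} if every Mori fibre space birational to it is isomorphic to it.
\end{definition}

\begin{theorem}
\label{rigid}
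The variety $X$ of Construction \ref{constr} is birationally rigid.
\end{theorem}

The closest earlier results concern dimensions $2$ and $3$. A.\,Trepalin proved that a form of $\Pro^1\times\Pro^1$ over a perfect field is birationally rigid exactly when its index is $4$ \cite[Theorem 1.7]{Tr22}. Equivariant rigidity of $(\Pro^1)^3$ is studied in \cite{CDK23} and \cite{St26}.

The fields $E$ and $E'$ correspond to the points and the hyperplanes of $\Pro^{m-1}(\F_3)$. This is a classical source of arithmetically equivalent fields \cite{Pe77}, and moving cohomology classes between such fields is a known device (see \cite{Pr17}). The incidence matrix is invertible modulo $2$, which gives stable birationality. The stabilizer of a few independent points contains a group of diagonal matrices, and this forces points on the corresponding fibres of $X$ to have large degree. These degree bounds, combined with the canonical bundle formula, give rigidity.

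The groups acting on $X$ and $X'$ are simple over $k$ but not absolutely simple. So Theorem \ref{main} leaves open the conjectures of Amitsur, Krashen and Koll\'ar and the quadratic Zariski problem. It shows that they do not follow from a principle valid for all projective homogeneous varieties.

The paper is organized as follows. In Section 2 we list the results that we use, and construct $X$ and $X'$. In Section 3 we study degrees of points on the fibres of the coordinate projections. In Section 4 we exclude non-canonical centres of codimension at least $3$. In Section 5 we untwist the centres of codimension $2$, and prove Theorems \ref{rigid} and \ref{main}.

\begin{notation}
All ground fields have characteristic zero. We write $\XX=X\otimes\kk$, and $R_{E/k}$ for Weil restriction. For a central simple algebra $Q$, the variety of right ideals of reduced dimension $d$ is $\SB_d(Q)$. For a prime divisor $G$ over a smooth variety, $a_G$ is its discrepancy, and $A_D(G)=1+a_G-\ord_G D$ is its log discrepancy with respect to a $\Q$-divisor $D$.
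\end{notation}

\section{Preliminaries}

We need the following special case of the index reduction formula.

\begin{theorem}[{\cite{Bl91}, \cite{MPW96}}]
\label{indred}
Let $Q$ be a central simple $F$-algebra of even degree and exponent at most $2$, let $\beta\in\Br(F)[2]$, and let $d\in\{1,2\}$. The index of $\beta$ over $F(\SB_d(Q))$ is $\min\{\ind\beta,\ d\cdot\ind(\beta+[Q])\}$.
\end{theorem}

The next theorem is the canonical bundle formula of Kawamata and Ambro.

\begin{theorem}[{\cite[Theorem 0.2]{Amb04}}]
\label{cbf}
Let $f\colon Y\to S$ be a surjective morphism with connected fibres of smooth projective varieties over an algebraically closed field. Let $(Y,\Delta)$ be a klt pair with $\Delta\geqslant0$ and $K_Y+\Delta\sim_\Q f^*N$. For a prime divisor $P$ over $S$ put $t(P)=\min A_\Delta(G)/e$, where $G$ runs over the prime divisors over $Y$ such that $\ord_G$ restricts to a positive multiple $e\cdot\ord_P$. Then for a smooth projective birational model $\sigma\colon S'\to S$ the sum $B=\sum_{P\subset S'}(1-t(P))P$ is finite, and $\sigma^*N-K_{S'}-B$ is the push-forward of a nef divisor from a higher model. In particular, it is nef if $\dim S\leqslant2$.
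\end{theorem}

Let $X$ be a smooth Fano variety over $k$ with Picard number $1$. A mobile linear system $\MM$ on $X$ has \emph{degree} $\mu>0$ if $\MM\equiv-\mu K_X$. A prime divisor $G$ over $\XX$ is \emph{non-canonical} for $\MM$ if $\ord_G\MM>\mu a_G$. If there is no such $G$, we call $\MM$ \emph{canonical}. We use the Noether--Fano criterion, whose proof is the same in every dimension and over every field of characteristic zero.

\begin{theorem}[{see \cite[Theorem 4.2]{Co95}}]
\label{NF}
Let $X''$ be a Mori fibre space. There is a very ample linear system on $X''$ such that a birational map $X\dashrightarrow X''$ is an isomorphism whenever the strict transform of this system on $X$ is canonical.
\end{theorem}

We also use Nadel vanishing, its relative form, and the connectedness of the non-klt locus of a pair $(Y,\Delta)$ with $\Delta\geqslant0$ and $-(K_Y+\Delta)$ ample (see \cite[Chapter 9]{La04}). Finally, if a mobile system on a smooth surface has log canonical threshold $c$ at a point, then two general members meet there with multiplicity at least $4/c^2$ by \cite{dFEM04}.

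Now we turn to the construction. Fix $m\geqslant5$. Let $I=\Pro^{m-1}(\F_3)$, let $I^*$ be the set of hyperplanes in $I$, and let $\Gamma=\operatorname{PGL}_m(\F_3)$. We identify subsets of $I$ with elements of $\F_2[I]$. Consider the $\Gamma$-equivariant map
$$
u\colon\F_2[I]\to\F_2[I^*],\qquad i\mapsto\sum_{H\not\ni i}H.
$$

\begin{lemma}
\label{code}
The map $u$ is an isomorphism. If $\HH\subset I^*$ and $1\leqslant|\HH|\leqslant4$, then $\sum_{H\in\HH}(I\setminus H)$ has more than $16$ elements.
\end{lemma}

\begin{proof}
A point is missed by $3^{m-1}$ hyperplanes, and two distinct points are both missed by $2\cdot3^{m-2}$ hyperplanes. So the transpose of $u$ is its inverse. This holds for every $m\geqslant1$.

Let $r$ be the rank of the linear forms defining the hyperplanes of $\HH$. The sum has $3^{m-r}w$ elements, where $w\geqslant1$ is the size of the analogous sum in $\Pro^{r-1}(\F_3)$. This suffices for $r\leqslant2$. For $r=3$ one has $w\geqslant2$, since the unique expression of a point as a sum of complements of lines has nine terms. For $r=4$ the sum consists of the points with an odd number of non-zero coordinates, so $w=20$.
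\end{proof}

\begin{construction}
\label{constr}
Let $\Omega_0$ be the open subset of the $k_0$-torus with coordinates $a_i,b_i$, $i\in I$, on which the $a_i$ are pairwise distinct. The group $\Gamma$ acts freely on $\Omega_0$. It permutes the quaternion algebras $Q_i=(a_i,b_i)$ over $\Omega_0$, and also the algebras $Q_H=\bigotimes_{i\notin H}Q_i$. Let $\Omega$ be the fibre product over $\Omega_0$ of the schemes $\SB_2(Q_H)$, $H\in I^*$. Put
$$
L_0=k_0(\Omega_0),\qquad L=k_0(\Omega),\qquad k=L^\Gamma.
$$
Let $E$ and $E'$ be the extensions of $k$ corresponding to the $\Gamma$-sets $I$ and $I^*$. The algebras $Q_i$ descend to a quaternion algebra over $E$. Let $C$ be its conic, and let
$$
\alpha\in\Br(E)[2]=H^2(k,\F_2[I])
$$
be its class. The algebras $Q_H$ descend to an algebra over $E'$. This is a corestriction, and its class is $u(\alpha)\in H^2(k,\F_2[I^*])$. The tautological ideals of reduced dimension $2$ descend too. So $u(\alpha)$ has index at most $2$, and it is the class of a conic $C'$ over $E'$. We put $X=R_{E/k}C$ and $X'=R_{E'/k}C'$.
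\end{construction}

\begin{proposition}
\label{stable}
The varieties $X\times\Pro^n$ and $X'\times\Pro^n$ are birational, and $X\not\cong X'$.
\end{proposition}

\begin{proof}
For an extension $F/k$ one has $X(F)\neq\varnothing$ if and only if $\alpha_F=0$. In that case $X_F$ is a Weil restriction of $\Pro^1$, so it is rational. The same holds for $X'$ and $u(\alpha)$. As $u$ is invertible, $X\times X'$ is birational to both $X\times\Pro^n$ and $X'\times\Pro^n$.

The Galois sets of extremal rays of $\XX$ and $\XX'$ are $I$ and $I^*$. They are not isomorphic, because the stabilizer of a point fixes no hyperplane.
\end{proof}

\begin{notation}
One has $X_L=\prod_{i\in I}C_i$, where $C_i$ is a conic with class $\alpha_i$. For $N\subset I$ put $\alpha_N=\sum_{i\in N}\alpha_i$. We fix an affine coordinate $x_i$ on each factor of $\XX$, and denote by $h_i$ the class of $\{x_i=0\}$.

For $T\subset I$ let $\Gamma_T$ be its pointwise stabilizer, and let $k_T=L^{\Gamma_T}$. Over $k_T$ one has $X=X_T\times X^T$, where $X_T=\prod_{i\in T}C_i$ and $X^T$ consists of the remaining factors. Put $F_T=k_T(X^T)$. Let $Y_T=X_T\otimes F_T$ be the generic fibre of the projection to $X^T$, and let $\YY_T$ be the geometric generic fibre.

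For a closed subset $Z$ of pure codimension $|T|$ let $\delta_T(Z)$ be the number of its points on $\YY_T$. This is the coefficient of $\prod_{i\in T}h_i$ in the class of $Z$. For $Z\subset X^R$ we put $\delta_T(Z)=\delta_T(Z\times X_R)$. In subscripts we abbreviate $\{i,j\}$ to $ij$.

Let $Z$ be irreducible of codimension $2$, over $L$ or over $\kk$. The pairs with $\delta_{ij}(Z)>0$ are the \emph{edges} of $Z$, and their union is the \emph{support} of $Z$. The complements of the edges index the transcendence bases among the coordinates on $Z$. Hence $Z$ is pulled back from the product of the factors in its support, and the edges form a connected graph by the exchange lemma.
\end{notation}

\begin{remark}
The varieties $X_L$ and $X'_L$ are birational. Indeed, the $\alpha_i$ and the $\alpha_{I\setminus H}$ come from two bases of $\F_2[I]$, and one passes from one basis to the other by exchanging one vector at a time. At each step the two exchanged conics are isomorphic over the function field of the product of the others (cf.\ \cite{Kol05}). So the action of $\Gamma$ is essential below.
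\end{remark}

\section{Degrees of points on the generic fibres}

In this section we prove the divisibility statements used in the rest of the paper.

\begin{lemma}
\label{chow}
The class in $\operatorname{CH}^c(\XX)$ of a cycle of codimension $c$ on $X_L$ is divisible by $2^{\lceil c/2\rceil}$. In particular, closed points of $Y_T$ and of $X_T\otimes L(X^T)$ have degree divisible by $2^{\lceil|T|/2\rceil}$.
\end{lemma}

\begin{proof}
Let $X_0=\prod\SB_1(Q_i)$ over $L_0$. The class $\alpha_T$ has index $2^{|T|}$ over the function field of the factors of $X_0$ outside $T$. Hence every cycle of codimension $c$ on $X_0$ has class divisible by $2^c$.

The Chow ring of $X_0\times\prod_H\SB_2(Q_H)$ surjects onto that of $X_L$. This variety is a fibre product of Grassmann bundles over $X_0$. So its Chow ring is generated over that of $X_0$ by the Chern classes of the tautological bundles of rank $2$. On $\XX$ such a bundle becomes $\OO(h)^{\oplus2}$ with $h=\pm\sum_{i\notin H}h_i$. Its Chern classes $2h$ and $h^2$ are divisible by $2$, because $h_i^2=0$. Thus all generators of the image of the Chow ring satisfy the assertion, and so do their products.
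\end{proof}

The next statement is a special case of the incompressibility theorem of Karpenko and Merkurjev \cite{KM08}.

\begin{corollary}
\label{dominant}
Every rational map $X\dashrightarrow X$ is dominant.
\end{corollary}

\begin{proof}
The first projection $X_L\times X_L\to X_L$ is a fibre product of projectivized vector bundles of rank $2$. Their tautological classes are congruent to $h_i+h_i'$ modulo $2$, where $h_i'$ comes from the second factor. By Lemma \ref{chow}, the class of the graph is congruent modulo $2$ to a multiple of $\prod(h_i+h'_i)$. So the two projections of the graph have degrees of the same parity, and both degrees are odd.
\end{proof}

For small $T$ the Galois action gives more.

\begin{lemma}
\label{index}
The following assertions hold.
\begin{enumerate}
\item[(i)] If $T\subset I$ is linearly independent, then $\alpha_T$ has index $2^{|T|}$ over $F_T$. In particular, closed points of $Y_T$ have degree divisible by $2^{|T|}$.
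\item[(ii)] If $|T|=4$ and some point of $T$ is outside the span of the other three, then closed points of $Y_T$ have degree divisible by $8$.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue by specialization. Take the fibre product over $\Omega_0$ of $\Omega$ and the schemes $\SB_1(Q_i)$, $i\notin T$. Its quotient $\Omega_T$ by $\Gamma_T$ is smooth and has function field $F_T$.

Let $F\supset k_0$ be a field with a continuous homomorphism $\Gal(\overline F/F)\to\Gamma_T$. Let $\beta\in H^2(F,\F_2[I])$ be the class of a quaternion algebra $(a,b)$ over the \'etale algebra corresponding to $I$. After multiplying $a$ by a square, we may assume that $a$ generates this \'etale algebra. Then $(a,b)$ defines an $F$-point of $\Omega_0/\Gamma_T$. This point lifts to $\Omega_T$ under the following condition:
\begin{itemize}
\item[$(*)$] $\beta$ vanishes on the orbits outside $T$, and $u(\beta)$ has index at most $2$ on every orbit in $I^*$.
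\end{itemize}
Zero-cycles on smooth projective families over $\Omega_T$ specialize to this point. So it suffices to prove the divisibilities for one class $\beta$ satisfying $(*)$. For $\beta$ supported on $T$, the component of $u(\beta)$ at $H$ is $\sum_{i\in T\setminus H}\beta_i$, taken over the field of definition of $H$.

(i) Choose a basis of $\F_3^m$ whose first $t$ vectors represent $T$. Let $F=k_0(a_1,b_1,\ldots,a_t,b_t)$ and $\beta_s=(a_s,b_s)$. Let the Galois group act on the $s$-th basis vector by the quadratic character of $a_s$ for $s\leqslant t$, and trivially for $s>t$. The stabilizer of $H$ multiplies its equation by a scalar. Hence the elements $a_s$ with $s\notin H$ are equal modulo squares in the field of definition of $H$. The sum of the corresponding $\beta_s$ is then a single symbol, so $(*)$ holds. The class $\beta_1+\ldots+\beta_t$ has index $2^t$ over $F$.

(ii) Write $T=T_0\cup\{j\}$, and choose a hyperplane $H_0\supset T_0$ with $j\notin H_0$. Put $F_0=L(X^{T_0})$ and $F=F_0((a))((b))$. Let the Galois group act through the quadratic character of $a$, by the reflection fixing $j$ and all points of $H_0$. Put $\beta_i=\alpha_i$ for $i\in T_0$, and $\beta_j=(a,b)$.

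The component of $u(\beta)$ at $H_0$ is $(a,b)$. Any other hyperplane $H$ either contains $j$ or has field of definition $F(\sqrt a)$. In both cases the component at $H$ is $\alpha_{T_0\setminus H}=\alpha_{I\setminus H}$, which has index at most $2$. So $(*)$ holds. A finite extension of $F$ splitting $(a,b)$ has even ramification index. If it also splits $\alpha_i$ for all $i\in T_0$, then its residue degree is divisible by $4$ by Lemma \ref{chow}.
\end{proof}

To handle the remaining triples and quadruples we need one more lemma.

\begin{lemma}
\label{plane}
Let $\Pi\subset I$ be a plane, let $T\subset\Pi$ contain distinct points $i,j,r$, and let $J\subset I\setminus\Pi$. A finite extension of $L(X_{\Pi\setminus T})$ that splits $\alpha_i$, $\alpha_j$ and $\alpha_r+\alpha_J$ has degree divisible by $8$.
\end{lemma}

\begin{proof}
Otherwise $\alpha_r+\alpha_J+\alpha_N$ has index at most $4$ over $L(X_{\Pi\setminus T})$ for each $N\subset\{i,j\}$. Over $L_0$ a sum of $s$ distinct classes $\alpha_l$ has index $2^s$. Applying Theorem \ref{indred} repeatedly, we obtain relations
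$$
\{r\}+J+N\equiv J_N+\sum_{H\in\HH_N}(I\setminus H)\pmod{\F_2[\Pi\setminus T]},
$$
where $|J_N|+|\HH_N|\leqslant2$ and $J_N$ is disjoint from $\Pi\setminus T$.

If two of the sets $\HH_N$ were different, then adding the two relations would give a sum as in Lemma \ref{code} with at most $13+3$ elements. So all $\HH_N$ are equal, and $J_N=J_\varnothing+N$. Some $J_N$ then contains both $i$ and $j$, so $J_N=\{i,j\}$ and $\HH_N=\varnothing$. In the corresponding relation $r$ occurs only on the left, a contradiction.
\end{proof}

\begin{proposition}
\label{eight}
Let $R\subset I$ be non-empty. Let $Z\subset X^R$ be an irreducible $k_R$-subvariety of codimension $2$ such that $k_R(Z)$ splits $\alpha_r$ for all $r\in R$. Then there is a set $T=R\sqcup\{i,j\}$ such that $Z$ contains a closed point of $(C_i\times C_j)\otimes F_T$ of degree divisible by $8$.
\end{proposition}

\begin{proof}
Let $Z_1$ be a component of $Z_L$. Each edge $\{i,j\}$ of $Z_1$ gives a closed point $z\in(C_i\times C_j)\otimes F_T$ whose degree is a multiple of $\delta_{ij}(Z_1)$. Its residue field splits all the conics indexed by $T$. So we are done if $|R|\geqslant3$ by Lemma \ref{chow}, and also if Lemma \ref{index} applies to $T$ for some edge.

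In the remaining case $|R|\leqslant2$, and $R\cup\{i\}$ and $R\cup\{j\}$ have the same span for every edge $\{i,j\}$. The edges form a connected graph, so $R$ and the support of $Z_1$ lie in a plane $\Pi$. Thus $Z_1=Z_0\times X^\Pi$ with $Z_0\subset X_{\Pi\setminus R}$. Take $r\in R$. By Theorem \ref{indred} the field $L(Z_0)$ splits $\alpha_r+\alpha_J$ for some $J\subset I\setminus\Pi$. For any edge $\{i,j\}$ this field has degree $\delta_{ij}(Z_1)$ over $L(X_{\Pi\setminus T})$, and Lemma \ref{plane} applies.
\end{proof}

\section{Non-canonical centres of codimension at least $3$}

In this section we prove the following proposition.

\begin{proposition}
\label{codim}
Let $\MM$ be a mobile linear system on $X$ defined over $k$. The centre of every non-canonical divisor of $\MM$ has codimension $2$.
\end{proposition}

In Lemmas \ref{klt}--\ref{lift} we fix an effective $\Q$-divisor $D\equiv d\sum h_i$ on $X$, defined over $k$, such that $d<2$ and all coefficients of $D$ are less than $1/2$.

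\begin{lemma}
\label{klt}
The pair $(X,D)$ is klt.
\end{lemma}

\begin{proof}
Otherwise let $W$ be the union of the components of maximal dimension of the non-klt locus. Choose $T$ with $\delta_T(W)>0$. The non-klt locus on $\YY_T$ consists of $\delta_T(W)$ points. It is connected, but $\delta_T(W)$ is even by Lemma \ref{chow}.
\end{proof}

For $R\subset I$ and a prime divisor $P$ over $\XX^R$ put
$$
t_R(P)=\min A_D(G)/e,
$$
where $\ord_G$ restricts to $e\cdot\ord_P$ with $e>0$. This number is constant on the orbits of $\Gal(\kk/k_R)$. Denote by $k_R(P)$ the residue field of the restriction of $\ord_P$ to $k_R(X^R)$. For $R'\subset R$ the divisor $P'=P\times\XX_{R\setminus R'}$ over $\XX^{R'}$ satisfies $t_{R'}(P')\geqslant t_R(P)$.

\begin{lemma}
\label{split}
There is a subset $R'\subset R$ such that $t_{R'}(P')=t_R(P)$ and $k_{R'}(P')$ splits $\alpha_r$ for all $r\in R'$.
\end{lemma}

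\begin{proof}
Put $\tau=t_R(P)$. Replace $R$ by a minimal subset $R'$ with $t_{R'}(P')=\tau$, and replace $P$ by $P'$. Let $\OO_P\subset k_R(X^R)$ be the valuation ring of $P$, and let $f$ be a uniformizer. On $X_R\times\operatorname{Spec}\OO_P$ consider the multiplier ideal $\JJ$ of the sum of the pullback of $D$ and $\tau\operatorname{div}(f)$. Since $d<2$, relative Nadel vanishing gives $H^1(\JJ)=0$. So $H^0(\OO/\JJ)$ is a cyclic $\OO_P$-module.

Let $\mathcal F\subset\OO/\JJ$ be the subsheaf generated by $f^{a_P}$. Its support is the union of the centres of the divisors $G$ with $A_D(G)\leqslant\tau\ord_Gf$. This set is non-empty, and it lies in the closed fibre by Lemma \ref{klt}. If one of these centres dominated a factor $C_r$ of the closed fibre, then we would have $t_{R\setminus\{r\}}(P\times\overline C_r)\leqslant\tau$, against the minimality of $R$. So the support is finite.

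Hence $\mathcal F$ contains the residue field of a closed point of $X_R\otimes k_R(P)$. This field is a submodule of a cyclic $\OO_P$-module and is killed by $f$. Therefore it is equal to $k_R(P)$.
\end{proof}

Let $T=R\sqcup\{i\}$ or $T=R\sqcup\{i,j\}$, and put $h=h_i$ or $h=h_i+h_j$ respectively. Let $S$ be the geometric generic fibre of $X^R\to X^T$. A prime divisor over $S$ determines a prime divisor over $\XX^R$, so $t_R$ is defined for it.

\begin{lemma}
\label{nef}
Let $\sigma\colon S'\to S$ be a smooth projective birational model. Then the sum $B_{S'}=\sum_{P\subset S'}(1-t_R(P))P$ is finite, and the divisor
$$
M_{S'}=\sigma^*(K_S+dh)-K_{S'}-B_{S'}
$$
is nef.
\end{lemma}

\begin{proof}
Apply Theorem \ref{cbf} to $\YY_T\to S$ and $D+D'$, where $D'\equiv(2-d)\sum_{r\in R}h_r$ is a general effective $\Q$-divisor with small coefficients. Adding $D'$ can only decrease the thresholds, and $t_R(P)\leqslant1$ for $P\subset S$. This gives finiteness. By Bertini's theorem we can choose $D'$ so that the threshold at a given curve of $S'$ does not change. Then $M_{S'}$ is the sum of a nef divisor and an effective divisor not containing this curve.
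\end{proof}

\begin{lemma}
\label{half}
For every prime divisor $P\subset\XX^R$ one has $t_R(P)>1/2$.
\end{lemma}

\begin{proof}
By Lemma \ref{split} we may assume that $k_R(P)$ splits $\alpha_r$ for all $r\in R$. For $R=\varnothing$ the claim is our assumption on the coefficients of $D$. Otherwise choose $i\notin R$ such that $P$ has positive degree in $x_i$, and put $T=R\cup\{i\}$. Then $P$ gives a closed point of $C_i\otimes F_T$ that lifts to $Y_T$. Its degree $\nu$ is divisible by $4$, by Lemma \ref{index}(i) if $|T|=2$ and by Lemma \ref{chow} otherwise. Lemma \ref{nef} gives $\nu(1-t_R(P))\leqslant d<2$.
\end{proof}

\begin{lemma}
\label{lift}
Let $P$ be a prime divisor over $\XX^R$ whose centre $Z$ has codimension $2$. If $t_R(P)<1$, then $\mult_{Z\times\XX_R}D>1$.
\end{lemma}

\begin{proof}
First we reduce to the case when $P$ is the exceptional divisor of the blowup of $Z$. Choose an edge of $Z$, and let $S$ be the corresponding surface. The divisor $P$ is reached by blowups $S=S_0\leftarrow S_1\leftarrow\ldots$ at points $p_s\in S_s$, where $p_s$ lies on the last exceptional curve $P_s$ for $s\geqslant1$. Put $b_s=1-t_R(P_s)$ and $m_s=M_{S_s}\cdot P_s$. Intersecting the formula of Lemma \ref{nef} with $P_{s+1}$ gives
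$$
b_{s+1}=\mult_{p_s}B_{S_s}+m_{s+1}-1.
$$
Nefness on the strict transform of $P_s$ gives $m_{s+1}\leqslant m_s$. If $b_1,\ldots,b_s\leqslant0$, then $\mult_{p_s}B_{S_s}\leqslant\mult_{p_0}B_S$, so $b_{s+1}\leqslant b_1$. Since some $b_s$ is positive, $b_1$ is positive. So we may replace $P$ by $P_1$.

Now $k_R(P)$ is purely transcendental over the function field of the image of $Z$ in $X^R$. By Lemma \ref{split} we may assume that this function field splits $\alpha_r$ for all $r\in R$. If $R=\varnothing$, then $t_R(P)=2-\mult_ZD$ and we are done.

Assume that $R\neq\varnothing$. Take $T$ and a closed point of degree $\nu$ divisible by $8$ from Proposition \ref{eight}. Let $S'\to S$ be the blowup of its $\nu$ geometric points. By Lemma \ref{nef},
$$
-K_{S'}\equiv B+M,
$$
where $M$ is nef, and $B=B_{S'}$ is effective and contains all the exceptional curves. If $-K_{S'}$ were nef, we would get $8-\nu=K_{S'}^2\geqslant-K_{S'}\cdot B>0$. So there is an irreducible curve $\Sigma_0$ with $\kappa=K_{S'}\cdot\Sigma_0\geqslant1$. It is not exceptional.

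Let $b$ be the coefficient of $\Sigma_0$ in $B$. Adjunction gives $\Sigma_0^2\geqslant-2-\kappa$, and hence
$$
0\geqslant(K_{S'}+B)\cdot\Sigma_0\geqslant\kappa-b(\kappa+2).
$$
One has $b<1/2$ by Lemma \ref{half}. Therefore $\kappa=1$ and $b\geqslant1/3$.

Let $\Sigma$ be the sum of the $q$ conjugates of $\Sigma_0$ over $F_T$, and let $(d_1,d_2)$ be the bidegree of its image in $S$. Intersecting $B\geqslant b\Sigma$ with the two rulings gives $d_1,d_2\leqslant6$. Both numbers are divisible by $q$, so $q\leqslant6$. Both are even by Lemma \ref{chow}. The image of $\Sigma$ has the same multiplicity at all $\nu$ points, so
$$
q=K_{S'}\cdot\Sigma\equiv-2(d_1+d_2)\pmod 8.
$$
Thus $q=4$. Then $d_1$ and $d_2$ are divisible by $4$, and the congruence gives $8\mid q$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{codim}]
Let $\mu$ be the degree of $\MM$. Assume that a non-canonical divisor $G$ has centre $W$ of codimension at least $3$. Choose $T$ with $\delta_T(W)>0$. Let $D$ be the average of many general members of $\MM$, multiplied by $d/(2\mu)$. For $d<2$ close to $2$ one has $A_D(G)<1$.

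Take distinct $i,j\in T$ and put $R=T\setminus\{i,j\}$. The valuation $\ord_G$ restricts to a multiple of $\ord_P$ for a divisor $P$ over $\XX^R$, and $t_R(P)<1$. The centre of $P$ is the image of $W$, which has codimension $2$. We apply Lemma \ref{lift}, and do the same for the conjugates of $W$ over $L$. By Lemma \ref{chow} these conjugates meet $\YY_T$ in at least four points. We conclude that for each of these points $p$ and all distinct $i,j\in T$, the system $\MM$ has multiplicity greater than $\mu$ along
$$
\{x_i=p_i,\ x_j=p_j\}\subset\YY_T.
$$

A mobile system of bidegree $(2\mu,2\mu)$ on $\Pro^1\times\Pro^1$ cannot have two points of multiplicity greater than $\mu$ on one fibre of a ruling. So if two of our points share one coordinate, they share all coordinates. We can therefore choose three of them, $p$, $p'$ and $p''$, that differ pairwise in every coordinate.

Take distinct $i,j,l\in T$, and give general values to the other coordinates. Restrict a general member of $\MM$ to the surface $\{x_j=p_j\}$ in the resulting threefold. The restriction contains the lines $\{x_i=p_i\}$ and $\{x_l=p_l\}$ with multiplicities greater than $\mu$. So both degrees of the residual curve are less than $\mu$. But this curve has multiplicity greater than $\mu$ at $(p'_i,p'_l)$ and at $(p''_i,p''_l)$. Intersecting it with a general curve of bidegree $(1,1)$ through these two points gives a contradiction.
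\end{proof}

\section{Non-canonical centres of codimension $2$}

In this section $\MM$ is a mobile linear system of degree $\mu$ on $X$ that is defined over $k$ and is not canonical. We construct a birational self-map of $X$ that lowers its degree. The two-dimensional analogue of this map is the Sarkisov link centred at a point of degree $4$ (see \cite[Theorem 2.6]{Isk96}). As in \cite[Lemma 4.3]{Tr22}, we identify the target by its Brauer classes.

\begin{lemma}
\label{centre}
There is a $k$-irreducible subvariety $Z\subset X$ of codimension $2$ with the following properties.
\begin{enumerate}
\item[(i)] One has $\mult_Z\MM>\mu$.
\item[(ii)] For all $i\neq j$ the variety $Z$ meets $\YY_{ij}$ in four points that are conjugate over $F_{ij}$. Their blowup is a del Pezzo surface of degree $4$.
\item[(iii)] For some $c<2/\mu$ the multiplier ideal $\JJ=\JJ(c\MM)$ is contained in the ideal $\II$ of $Z$, and $\JJ=\II$ outside a set of codimension $3$.
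\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be the union of the subvarieties of codimension $2$ along which $\MM$ has multiplicity greater than $\mu$. It is non-empty by Proposition \ref{codim}. Let $c$ be the least log canonical threshold of $\MM$ at a point of codimension $2$, so that $c<2/\mu$. Let $Z'$ be the union of the subvarieties of codimension $2$ where the threshold equals $c$.

Along each component of $Z\cup Z'$ two general members of $\MM$ meet with multiplicity greater than $\mu^2$. Their intersection number on $\YY_{ij}$ is $8\mu^2$, so $\delta_{ij}(Z\cup Z')<8$. For any $k$-subvariety of codimension $2$ the number $\delta_{ij}$ is independent of the pair, because $\Gamma$ is doubly transitive. So it is positive, and it is divisible by $4$ by Lemma \ref{index}(i). Thus $Z=Z'$ is irreducible over $k$, and it meets $Y_{ij}$ in one point of degree $4$. This also gives (iii).

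Since $\MM$ is mobile, no two of the four points lie on a fibre of a ruling, and the four points do not lie on a curve of bidegree $(1,1)$. This gives (ii).
\end{proof}

Below $K$ is the canonical class of the product of lines under consideration.

\begin{lemma}
\label{sections}
Let $i\in T\subset I$. On $\YY_T$ one has
$$
h^0(\II(-K-h_i))\leqslant2,\qquad h^0(\II(-K))\leqslant2|T|+1.
$$
Sections of $\II(-K-h_i)$ restrict injectively to a general fibre $\{x_j=\mathrm{const}\}$ for $j\neq i$. If $T$ is a linearly independent triple, then $h^0(\II(-K-h_i))=2$, and the curve $Z_T=Z\cap\YY_T$ satisfies $\chi(\OO_{Z_T})\leqslant-4$.
\end{lemma}

\begin{proof}
The kernel of the restriction is $H^0(\II(-K-h_i-h_j))$, which is zero by Lemma \ref{centre}(ii). Repeating this, we embed $H^0(\II(-K-h_i))$ into $H^0(\Pro^1,\OO(1))$. This space of sections is in turn the kernel of the restriction of $H^0(\II(-K))$ to a general fibre $\{x_i=\mathrm{const}\}$. The second bound follows by induction.

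Let $T$ be an independent triple, and put $\chi=\chi(\OO_{\YY_T}/\JJ)$. The scheme defined by $\JJ$ has degree $4$ over each factor. Therefore
$$
\chi(\JJ(1,1,1))=-4-\chi,\qquad\chi(\JJ(2,2,2))=3-\chi.
$$
The bundle $\OO(1,1,1)^{\oplus8}$ descends to $Y_T$. Its endomorphism algebra has class $\alpha_T$, so it is a division algebra of dimension $64$ by Lemma \ref{index}(i). This algebra acts on the cohomology of the tensor product of the bundle with $\JJ$. Hence $8$ divides $-4-\chi$.

As $2c\mu<4$, Nadel vanishing gives $3-\chi=h^0(\JJ(2,2,2))$, which lies between $0$ and $7$. Thus $\chi=-4$ and $h^0(\II(-K))=7$. Restricting to $\{x_i=\mathrm{const}\}$, we get $h^0(\II(-K-h_i))\geqslant7-5$. Finally, $\II/\JJ$ has finite length on $\YY_T$, so $\chi(\OO_{Z_T})\leqslant\chi$.
\end{proof}

On $\YY_{ij}$ the sections of $\II(-K-h_i)$ form a pencil, which is a conic bundle on the del Pezzo surface. We call it the \emph{conic pencil}. It has four reducible members, one for each point of $Z$, and they are conjugate over $F_{ij}$. We now glue these pencils.

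\begin{lemma}
\label{pencil}
For every $i\in I$ the space $U_i=H^0(\XX,\II(-K-h_i))$ defines a pencil without fixed components. It cuts out the conic pencil on each $\YY_{ij}$.
\end{lemma}

\begin{proof}
Put $\Phi=\kk(x_s: s\neq i)$. By a \emph{coordinate} we mean a generator of $\kk(X)=\Phi(x_i)$ over $\Phi$. The conic pencil on $\YY_{ij}$ is given by a coordinate $z_j$. Let
$$
\nabla_j=\partial_j-\frac{\partial_jz_j}{\partial_iz_j}\,\partial_i
$$
be the vector field tangent to its members. The coefficient of $\partial_i$ is a polynomial in $x_i$ of degree at most $2$. So $\rho_{jl}=[\nabla_j,\nabla_l]$ lies in the Lie algebra $\mathfrak{sl}_2(\Phi)$ of vector fields on $\Pro^1_\Phi$. If $i,j,l$ are independent, then Lemma \ref{sections} provides a coordinate killed by $\nabla_j$ and $\nabla_l$, so $\rho_{jl}=0$.

\emph{Step 1: all $\rho_{jl}$ vanish.} Assume that $\rho_{jl}\neq0$, so that $j$ and $l$ lie on a line $\Lambda$ through $i$. By the Jacobi identity $\rho_{jl}$ commutes with $\nabla_s$ for all $s\notin\Lambda$. The group $\Gal(\kk/k_{\{i\}})$ permutes the fields $\nabla_j$, up to factors depending only on $x_j$, and it is transitive on the lines through $i$. So each such line carries a non-zero bracket.

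Brackets from different lines commute, and commuting elements of $\mathfrak{sl}_2(\Phi)$ are proportional. Hence all non-zero brackets have the same zero divisor $\Theta\subset\Pro^1_\Phi$, of degree $2$. It is defined over $F_{\{i\}}$. It is reduced, because $Y_{\{i\}}$ has no rational point.

For any $s\neq i$ some non-zero bracket commutes with $\nabla_s$. Written in the coordinate $z_s$, it has coefficients independent of $x_s$. So the discriminant of $\Theta$ in $\Phi^*/\Phi^{*2}$ has a representative independent of $x_s$. This holds for all $s$, so the square-free polynomial representing it is constant. Thus $\Theta$ splits, and gives two prime divisors $\Theta_1,\Theta_2\subset\XX$.

The same expression shows that on $\YY_{is}$ these divisors lie in two members of the conic pencil. This pair of members is Galois-stable over $F_{is}$, so neither of them is reducible. Hence $\Theta_1$ and $\Theta_2$ cut out whole members for every $s$, and both have class $-K-h_i$. A function with divisor $\Theta_1-\Theta_2$ is then a coordinate killed by all $\nabla_s$. This contradicts $\rho_{jl}\neq0$.

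\emph{Step 2: some coordinate is killed by all $\nabla_j$.} Suppose that a coordinate $y$ is killed by $\nabla_j$ for $j\in N$, and take $l\notin N\cup\{i\}$. By Step 1 the expression of $\nabla_l$ in the coordinate $y$ does not involve the $x_j$ with $j\in N$. Write $z_l$ as a fractional linear function of $y$, and give general values to these $x_j$ in its coefficients. We get a coordinate killed by $\nabla_l$ and by all $\nabla_j$, $j\in N$.

By induction we obtain a coordinate $y$ killed by all $\nabla_j$. It defines a pencil $U$ without fixed components that cuts out all the conic pencils. In particular, $U$ has class $-K-h_i$.

\emph{Step 3: $U$ vanishes on $Z$.} Let $Z_1$ be a geometric component of $Z$. If an edge of $Z_1$ contains $i$, then $U$ vanishes on $Z_1$ by construction. Suppose that $Z_1$ has an edge $\{j,l\}$ with $T=\{i,j,l\}$ independent. A coordinate killed by $\nabla_j$ and $\nabla_l$ is unique up to a fractional linear transformation independent of $x_j$ and $x_l$. So $U$ restricts to the pencil of Lemma \ref{sections} on $\YY_T$, and again it vanishes on $Z_1$.

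In the remaining case the support of $Z_1$ lies on a line of $I$. The same is then true for every component of $Z$, since they are conjugate. So for an independent triple $T$ the curve $Z_T$ consists of twelve lines, four in each coordinate direction. By Lemma \ref{centre}(ii) each of them meets at most one line of each other direction. Thus there are at most twelve intersecting pairs, and lines through a common point meet like coordinate axes. Hence $\chi(\OO_{Z_T})\geqslant0$, contrary to Lemma \ref{sections}.

So $U\subset U_i$, and equality holds by Lemma \ref{sections}.
\end{proof}

The Galois group permutes the pencils $U_i$. So they define a rational map
$$
\varphi\colon X\dashrightarrow X^+=R_{E/k}C^+
$$
for some conic $C^+$ over $E$. The class of a point of $C^+$ pulls back to $-K-h_i$. The obstruction in $\Br(E)$ to descending a divisor class is compatible with pullback, so $[C^+]=\alpha$. Hence $X^+\cong X$.

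\begin{proposition}
\label{untwist}
The map $\varphi$ is birational, and the strict transform of $\MM$ on $X^+$ has degree less than $\mu$.
\end{proposition}

\begin{proof}
Put $V=H^0(\XX,\II(-K))$, and let $\psi\colon\XX\dashrightarrow\Pro(V^*)$ be the evaluation map. For $x\in\XX$ let $V_x\subset V$ be the sum of the spaces $\ell_iU_i$, where $\ell_i\in H^0(\OO(h_i))$ vanishes at $x$. For $y\in\XX^+$ let $V^y\subset V$ be the sum of the spaces $H^0(\OO(h_i))s_i$, where $s_i\in U_i$ is the member given by the $i$-th coordinate of $y$.

Let $x$ be general. On the $i$-th coordinate line through $x$ the space $\ell_iU_i$ restricts injectively, and the other summands of $V_x$ vanish. So $\dim V_x=2n$. By Lemma \ref{sections} we get $\dim V=2n+1$, and $\psi(x)$ is the only point of $\Pro(V^*)$ that annihilates $V_x$.

Let $O\subset\Pro(V^*)$ be the set of functionals that induce a bilinear form of rank one on $H^0(\OO(h_i))\otimes U_i$ for every $i$. The two kernels of these forms define maps $O\to\XX$ and $O\to\XX^+$. Their fibres are open in the linear spaces annihilating $V_x$ and $V^y$ respectively. Over a dense open set $X^\circ\subset\XX$ the first map is inverse to $\psi$. So $\psi$ identifies each fibre of $\varphi|_{X^\circ}$ with an open subset of a linear space. By Corollary \ref{dominant} a general fibre is finite and non-empty. Hence $\varphi$ is birational, and $\dim V^y=2n$ for general $y$.

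It follows that $\psi\circ\varphi^{-1}$ is given by the maximal minors of a $2n\times(2n+1)$ matrix with two rows linear in each coordinate of $y$. So the strict transform of $|V|$ on $X^+$ has degree at most $1$.

Let $G$ run over the prime divisors of $\XX^+$ contracted by $\varphi^{-1}$. If a mobile system $\NN$ on $X$ has degree $\lambda$ and its strict transform has degree $\lambda^+$, then
\begin{equation}
\label{degree}
(\lambda-\lambda^+)(-K_{X^+})\equiv\sum_G(\ord_G\NN-\lambda a_G)\,G.
\end{equation}
We apply this formula to three systems.

First take $\NN=|V|$, which is mobile of degree $1$. By Lemma \ref{pencil} its base ideal equals $\II$ at all points of codimension $2$. So it is canonical by Proposition \ref{codim}. As $\lambda^+\leqslant1$, formula \eqref{degree} forces $\ord_G|V|=a_G$ for every $G$.

Next take the strict transform $\NN$ of $|-K_{X^+}|$. It is spanned by the product of the spaces $U_i^2$, and it has degree $2n-1$. By \eqref{degree} there is at least one divisor $G$. Since $\ord_GU_i\geqslant\ord_G|V|$, we have
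$$
\ord_G\NN\geqslant2n\,a_G>(2n-1)a_G.
$$
By Proposition \ref{codim} the centre of each $G$ has codimension $2$. So it is a component of $Z$, and $\ord_G\II=a_G$. The inequality $1+a_G\geqslant2\ord_G\II$ now gives $a_G=1$. Thus $G$ is the exceptional divisor of the blowup of this component.

Finally, take $\NN=\MM$. Every coefficient on the right of \eqref{degree} equals $\mult_Z\MM-\mu>0$. So the degree drops.
\end{proof}

Now we prove the theorems stated in the introduction.

\begin{proof}[Proof of Theorem \ref{rigid}]
Let $X''$ be a Mori fibre space birational to $X$, with the linear system of Theorem \ref{NF}. Degrees of mobile systems on $X$ lie in $\frac12\mathbb Z_{>0}$. So we can choose a birational map $X\dashrightarrow X''$ for which the strict transform $\MM$ of this system has the least degree. By Proposition \ref{untwist} and the isomorphism $X^+\cong X$, the system $\MM$ is canonical. By Theorem \ref{NF} the map is an isomorphism.
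\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $X$ and $X'$ from Construction \ref{constr}. Assertion (1) is proved in Proposition \ref{stable}. The variety $X'$ is a smooth Fano variety with Picard number $1$, so it is a Mori fibre space. It is not isomorphic to $X$ by Proposition \ref{stable}. Hence it is not birational to $X$ by Theorem \ref{rigid}.
\end{proof}

\end{document}
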